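\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[width=15cm,height=24cm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\IR}{{\mathbb R}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}

\begin{document}

\title{The simplex conjecture for spherical caps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $m\leq n+1$ congruent caps cover the largest part of the sphere $S^{n-1}$ when their centers form a regular simplex, and we determine the equality cases. This conjecture, which goes back to work of Fejes T\'oth and of Landau and Slepian, was known for $m\leq 4$. The proof attaches a positive semi-definite matrix to an optimal configuration and shows that its entries also obey a reverse Cauchy-Schwarz inequality. As an application, we extend Mulgund's recent comparison theorem for Gaussian maxima to all rotation invariant distributions. We also obtain Fejes T\'oth's moment theorem for simplices in every dimension and the optimality of the simplex code under every radially decreasing noise.
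\end{abstract}
\maketitle

\section{Introduction and main results}

Let $v_1,\ldots,v_m$ be points of the unit sphere $S^{n-1}\subset\IR^n$, let $0<t<1$, and consider the congruent caps
$$
C_t(v_i)=\{x\in S^{n-1}:\inner{x}{v_i}\geq t\}.
$$
Where should the centers be placed so that the caps cover as much of the sphere as possible? When $m\leq n+1$ there is an obvious candidate. We say that unit vectors $u_1,\ldots,u_m$ form a \emph{regular simplex} if
$$
\inner{u_i}{u_j}=-\frac{1}{m-1}\quad\mbox{for all $i\neq j$}.
$$
This configuration is certainly optimal if its caps are so small that they do not overlap, or so large that they cover the sphere. The simplex conjecture for spherical caps asserts that it is optimal for all the radii in between as well.

Our main result confirms the conjecture. We write $\sigma$ for the uniform probability measure on $S^{n-1}$.

\begin{theorem}\label{main}
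Let $n\geq2$, $2\leq m\leq n+1$ and $0<t<1$, and let $u_1,\ldots,u_m\in S^{n-1}$ form a regular simplex.
\begin{itemize}
\item[$(i)$] For all $v_1,\ldots,v_m\in S^{n-1}$,
\begin{equation}\label{main1}
\sigma\Big(\bigcup_{i=1}^mC_t(v_i)\Big)\leq\sigma\Big(\bigcup_{i=1}^mC_t(u_i)\Big).
\end{equation}
\item[$(ii)$] If the caps $C_t(u_i)$ have overlapping interiors and do not cover $S^{n-1}$, then equality holds in \eqref{main1} only when $v_1,\ldots,v_m$ form a regular simplex.
\end{itemize}
\end{theorem}

\begin{remark}\rm
The interiors of the caps $C_t(u_i)$ overlap exactly when
\begin{equation}\label{overlap}
2t^2-1<-\frac1{m-1}.
\end{equation}
For $m=n+1$, part $(ii)$ therefore concerns the range $1/n<t<\sqrt{(n-1)/(2n)}$. Outside the range of $(ii)$, the optimal configurations are precisely the packings or the coverings.
\end{remark}

\begin{remark}\rm
The proof uses only local optimality. In the range of $(ii)$, the covered area has no local maximum with distinct centers other than the regular simplex; see Proposition \ref{local}.
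\end{remark}

On $S^2$, inequality \eqref{main1} follows from the moment theorem of Fejes T\'oth \cite{FT}; see also \cite{Bor}. Landau and Slepian \cite{LS} proposed an extension of his method to all dimensions, in order to prove that the simplex code is optimal for the Gaussian channel. Their argument turned out to be valid only for at most four points. Accounts of the problem, and of its relation to the weak simplex conjecture and the simplex mean width conjecture, can be found in \cite{BKT,Lit}.

The Gaussian consequences of \eqref{main1} were established only this year. Mulgund proved the weak simplex conjecture in \cite{Mul1}. In \cite{Mul2} he showed that, among centered Gaussian vectors with unit variances, the regular simplex gives the stochastically largest maximum. This statement is an average of \eqref{main1} over the radius of the caps, and it does not yield the inequality for an individual radius. The spherical statement is still listed as a conjecture by Jin, Ke and Wang \cite[Conjecture 2.1]{JKW}, and to our knowledge it was open for every $m\geq5$.

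Part of our argument resembles an idea of Chen, Dafnis and Paouris \cite{CDP}. They vary the covariance of a Gaussian vector and integrate by parts, so that the H\"older and reverse H\"older inequalities for a product of functions are decided by the sign of a single symmetric matrix. The uncovered area is also the integral of a product of functions of correlated variables, namely the variables $\inner{x}{v_i}$. These are not Gaussian, but integration by parts still produces a matrix $M$, and optimality forces $M$ to be positive semi-definite, so that $M_{ii}M_{jj}\geq M_{ij}^2$. The new step is the reverse inequality
$$
M_{ii}M_{jj}\leq M_{ij}^2
$$
for neighboring caps. It comes from an inequality of Pr\'ekopa-Leindler type, and its equality case forces the configuration to be symmetric.

Integrating Theorem \ref{main} over the radius gives the following extension of Mulgund's theorem.

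\begin{theorem}\label{rot}
Let $n,m$ and $u_1,\ldots,u_m$ be as in Theorem \ref{main}, and let $Z$ be a random vector in $\IR^n$ with a rotation invariant law. Then for all $v_1,\ldots,v_m\in S^{n-1}$ and all $t\in\IR$,
\begin{equation}\label{rot1}
\IP\Big(\max_{i\leq m}\inner{Z}{v_i}\leq t\Big)\geq\IP\Big(\max_{i\leq m}\inner{Z}{u_i}\leq t\Big).
\end{equation}
\end{theorem}

From it we will deduce:
\begin{itemize}
\item[(I)] The moment theorem for $m\leq n+1$ points of $S^{n-1}$.
\item[(II)] The minimality of the regular circumscribed simplex for every rotation invariant measure.
\item[(III)] Sharp bounds for unions and intersections of balls, and the optimality of the simplex code for every radially decreasing noise.
\item[(IV)] New proofs of the Gaussian results of \cite{Mul1,Mul2}.
\end{itemize}

Section \ref{sec2} contains the proof of Theorem \ref{main}. Theorem \ref{rot} and the applications (I)--(IV) are treated in Section \ref{sec3}.

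\section{Proof of Theorem \ref{main}}\label{sec2}

On the circle, equally spaced arcs either have disjoint interiors or cover everything, so the case $n=2$ is trivial. Throughout this section $n\geq3$ and $0<t<1$. We denote by $B$ the closed unit ball of $\IR^n$ and by $\vol_k$ the $k$-dimensional Hausdorff measure. For $v=(v_1,\ldots,v_m)\in(S^{n-1})^m$, set
$$
P=\{x\in\IR^n:\inner{x}{v_i}\leq t\mbox{ for all }i\},\qquad U_t(v)=\vol_{n-1}(P\cap S^{n-1}).
$$
Thus $U_t(v)$ is the uncovered area, which we want to minimize. It is jointly continuous in $(t,v)$.

Suppose that the $v_i$ are distinct. We write
$$
H_i=\{x:\inner{x}{v_i}=t\},\qquad F_i=P\cap H_i,\qquad F_{ij}=F_i\cap F_j,
$$
and $\rho_{ij}=\inner{v_i}{v_j}$, $\beta_{ij}=(1-\rho_{ij}^2)^{1/2}$. We will often use the following fact:
\begin{equation}\label{three}
\mbox{if $i,j,l$ are distinct and $H_i\cap H_j\neq\emptyset$, then $H_l$ does not contain $H_i\cap H_j$.}
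\end{equation}
Indeed, otherwise $v_l$ would be an affine combination of $v_i$ and $v_j$, whereas a line meets the sphere in at most two points. Define a symmetric $m\times m$ matrix $M=M(v)$ by
\begin{equation}\label{defM}
M_{ij}=\frac{\vol_{n-2}(F_{ij}\cap B)}{\beta_{ij}}\quad(i\neq j),\qquad
M_{ii}=-\sum_{j\neq i}\rho_{ij}M_{ij},
\end{equation}
where $M_{ij}=0$ if $v_j=-v_i$. By \eqref{three} and dominated convergence, $M$ is continuous on the set of configurations with distinct points. Antipodal pairs cause no difficulty, because $H_i\cap H_j$ misses $B$ when $\rho_{ij}$ is close to $-1$.

\subsection{Integration by parts and the algebraic criterion}

The first lemma says that the numbers $M_{ij}$ are the derivatives of the uncovered area with respect to the correlations $\rho_{ij}$. It is a version of Csik\'os's formula for unions of balls \cite{Cs}, and a spherical counterpart of Plackett's Gaussian identity \cite{Pl}.

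\begin{lemma}\label{lem1}
Along any smooth path $v(\varepsilon)$ of configurations with distinct points,
\begin{equation}\label{deriv}
\frac{d}{d\varepsilon}U_t(v(\varepsilon))=\sum_{i<j}M_{ij}(v(\varepsilon))\,\frac{d\rho_{ij}}{d\varepsilon}.
\end{equation}
\end{lemma}

\begin{proof}
Let $W_k$ be a smooth nonincreasing function that equals $1$ on $(-\infty,1]$ and $0$ on $[1+1/k,\infty)$. Put $G_k(x)=W_k(|x|^2)$ and $\omega_k(x)=-2W_k'(|x|^2)$, so that $\nabla G_k(x)=-\omega_k(x)x$. At a point $x$, the facet $F_i$ moves with outer normal velocity $-\inner{x}{\dot v_i}$. Hence
$$
\frac{d}{d\varepsilon}\int_P\omega_k=-\sum_i\int_{F_i}\inner{x}{\dot v_i}\,\omega_k=\sum_i\int_{F_i}\inner{\nabla G_k}{\dot v_i}.
$$
The vector $\dot v_i$ is orthogonal to $v_i$, so we may apply the divergence theorem inside $H_i$. By \eqref{three}, the boundary of $F_i$ is the union of the sets $F_{ij}$, $j\neq i$, which overlap only in null sets. The outer unit normal along $F_{ij}$ is $(v_j-\rho_{ij}v_i)/\beta_{ij}$. Omitting antipodal pairs, we get
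$$
\frac{d}{d\varepsilon}\int_P\omega_k=\sum_{i\neq j}\frac{\inner{\dot v_i}{v_j}}{\beta_{ij}}\int_{F_{ij}}G_k
=\sum_{i<j}\frac{\dot\rho_{ij}}{\beta_{ij}}\int_{F_{ij}}G_k.
$$
Integrate this over a compact interval of $\varepsilon$ and let $k\to\infty$. In polar coordinates,
$$
\int_P\omega_k=\int_0^\infty-2W_k'(r^2)\,r^{n-1}U_{t/r}(v)\,dr\longrightarrow U_t(v),
$$
while $\beta_{ij}^{-1}\int_{F_{ij}}G_k$ converges boundedly to $M_{ij}$. This proves the integrated form of \eqref{deriv}, and the continuity of $M$ finishes the proof.
\end{proof}

We now derive the matrix criterion. The perturbation into an unused dimension in its proof is familiar from the theory of stress matrices \cite{Con}. Optimality conditions for an extremal correlation matrix are also used in the Gaussian argument of \cite{Mul2}.

\begin{lemma}\label{lem2}
Let $m\leq n+1$ and let $v$ be a local minimizer of $U_t$ with distinct points. Then
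\begin{equation}\label{equil}
\sum_{j=1}^mM_{ij}v_j=0\quad\mbox{for all $i$},
\end{equation}
and $M$ is positive semi-definite.
\end{lemma}

\begin{proof}
Moving only $v_i$ in \eqref{deriv}, we see that $\sum_{j\neq i}M_{ij}v_j$ is a multiple of $v_i$. By \eqref{defM}, the multiple is $-M_{ii}$. This gives \eqref{equil}.

Suppose first that some unit vector $e$ is orthogonal to all the $v_i$. For $c\in\IR^m$, let $v_i(\varepsilon)=\cos(\varepsilon c_i)v_i+\sin(\varepsilon c_i)e$. Then
$$
\frac{d\rho_{ij}}{d\varepsilon}=\varepsilon\big(2c_ic_j-\rho_{ij}(c_i^2+c_j^2)\big)+O(\varepsilon^3).
$$
By Lemma \ref{lem1} and the continuity of $M$, the derivative of $U_t$ along this path equals $\varepsilon\inner{Mc}{c}+o(\varepsilon)$. Minimality gives $\inner{Mc}{c}\geq0$.

Suppose next that the $v_i$ span $\IR^n$. Their linear relations form a space of dimension $m-n\leq1$, so by \eqref{equil} the symmetric matrix $M$ has rank at most one. The sum of its entries is $\sum_{i\neq j}(1-\rho_{ij})M_{ij}$, which is positive unless $M=0$. Hence $M$ is positive semi-definite in this case too.
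\end{proof}

\begin{example}\rm
For the regular simplex, all the entries of $M$ are equal. For a square inscribed in a great circle of $S^2$ and $t<1/\sqrt2$, the matrix $M$ is a positive multiple of the adjacency matrix of a $4$-cycle. The square satisfies \eqref{equil}, but it fails the semi-definiteness test.
\end{example}

\subsection{A reverse Cauchy-Schwarz inequality for log-concave functions}

Ball \cite{Ball} proved that $x\mapsto(\int_0^\infty r^{p-1}f(rx)\,dr)^{-1/p}$ is convex when $f$ is an even log-concave function and $p\geq1$. The next lemma is an infinitesimal form of this convexity at $p=0$, a limiting case that appears in the work of Gardner and Zhang \cite{GZ}. Since we need the equality case, we give a direct proof. It uses one-dimensional transportation, in the manner of Busemann \cite{Bus} and Ball.

\begin{lemma}\label{lem3}
Let $f:[0,\infty)^2\to[0,\infty)$ be a bounded log-concave function with bounded support. Assume that $f_1(s)=f(s,0)$ and $f_2(s)=f(0,s)$ both tend to $f_0=f(0,0)>0$ as $s\downarrow0$, and set $p_k=\sup\{s:f_k(s)>0\}$. Suppose that
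$$
J_1(\varepsilon)=\int_0^\infty f(s,\varepsilon)\,ds\quad\mbox{and}\quad J_2(\varepsilon)=\int_0^\infty f(\varepsilon,s)\,ds
$$
have right derivatives $-A_1$ and $-A_2$ at $0$, where $A_1,A_2>0$. Then
\begin{equation}\label{rcs}
A_1A_2\leq f_0^2.
\end{equation}
If equality holds, there is $\lambda>0$ such that, for every $s\in(0,p_1)$, the function $f$ is constant on the segment from $(s,0)$ to $(0,\lambda s)$.
\end{lemma}

\begin{proof}
The function $f_k$ is positive and continuous on $[0,p_k)$. Define $T:(0,p_1)\to(0,p_2)$ by
$$
\int_s^{p_1}f_1(r)\,\frac{dr}r=\int_{T(s)}^{p_2}f_2(r)\,\frac{dr}r.
$$
As functions of their lower limits, both integrals decrease from $\infty$ to $0$. So $T$ is an increasing $C^1$ bijection, and
$$
\kappa(s):=\frac{sT'(s)}{T(s)}=\frac{f_1(s)}{f_2(T(s))}.
$$
For $s\in(0,p_1)$ and $\theta\in[0,1]$, write
$$
f\big((1-\theta)s,\theta T(s)\big)=f_1(s)\,\kappa(s)^{-\theta}e^{\psi_s(\theta)}.
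$$
The function $\psi_s$ is concave and vanishes at $0$ and $1$. Therefore $\psi_s\geq0$, and with $\delta(s)=\psi_s(1/2)$ we have $\psi_s(\theta)\geq2\theta\delta(s)$ for $\theta\leq1/2$.

Fix $0<\varepsilon<p_2$ and let $s_\varepsilon=T^{-1}(\varepsilon)$. For $s\in(s_\varepsilon,p_1)$, take $\theta=\varepsilon/T(s)$ and $r(s)=(1-\theta)s$. Then $r(s)>0$ and $r'(s)=1-\theta+\theta\kappa(s)>0$. The arithmetic-geometric mean inequality yields
\begin{equation}\label{amgm}
f(r(s),\varepsilon)\,r'(s)=f_1(s)\,\frac{1-\theta+\theta\kappa(s)}{\kappa(s)^{\theta}}\,e^{\psi_s(\theta)}\geq f_1(s).
\end{equation}
A change of variables gives
$$
J_1(\varepsilon)-J_1(0)+\int_0^{s_\varepsilon}f_1(s)\,ds\geq\int_{s_\varepsilon}^{p_1}\big(f(r(s),\varepsilon)r'(s)-f_1(s)\big)\,ds.
$$
Divide by $\varepsilon$ and let $\varepsilon\downarrow0$. The integrand on the right is nonnegative, so Fatou's lemma and \eqref{amgm} lead to
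$$
A_1+E\leq f_0\liminf_{s\downarrow0}\frac{s}{T(s)},\qquad\mbox{where}\quad
E=\int_0^{p_1}\frac{f_1}{T}\,(\kappa-1-\log\kappa+2\delta)\,ds\geq0.
$$
Exchanging the two variables replaces $T$ by $T^{-1}$ and gives
$$
A_2\leq f_0\liminf_{s\downarrow0}\frac{T(s)}s.
$$
Since $A_1,A_2>0$, both lower limits are positive. Hence both are finite and their product is at most one. Thus $(A_1+E)A_2\leq f_0^2$, which proves \eqref{rcs}.

If equality holds, then $E=0$. The functions $\kappa$ and $\delta$ are continuous, the latter because $(s/2,T(s)/2)$ is interior to the support of $f$. So $\kappa\equiv1$ and $\delta\equiv0$. The first identity means that $T(s)=\lambda s$ for a constant $\lambda$, and the second forces $\psi_s\equiv0$. Together they give the last assertion.
\end{proof}

\subsection{The two-by-two minors}

We apply Lemma \ref{lem3} to two adjacent facets of $P$. Let
$$
D_i=\{x\in S^{n-1}\cap H_i:\inner{x}{v_l}<t\mbox{ for all }l\neq i\}
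$$
be the part of the boundary of the $i$-th cap that lies in no other cap. Let $R_{ij}$ be the reflection in the hyperplane $(v_i-v_j)^\perp$. For $x\in H_i$, it is given by
\begin{equation}\label{refl}
R_{ij}x=x+\frac{t-\inner{x}{v_j}}{1-\rho_{ij}}\,(v_j-v_i).
\end{equation}

\begin{proposition}\label{minor}
Suppose that $v$ has distinct points and satisfies \eqref{equil}. Let $i\neq j$ be such that $M_{ij}$, $M_{ii}$ and $M_{jj}$ are positive. Then
\begin{equation}\label{minor1}
M_{ii}M_{jj}\leq M_{ij}^2.
\end{equation}
If equality holds, then $R_{ij}(D_i)\subset P$.
\end{proposition}

\begin{proof}
Write $\rho=\rho_{ij}$, $\beta=\beta_{ij}$ and $L=\{v_i,v_j\}^\perp$. Set
$$
\tau_i=\frac{\rho v_i-v_j}\beta,\qquad\tau_j=\frac{\rho v_j-v_i}\beta,\qquad
h=\frac{t\beta}{1+\rho},\qquad y=\frac{t(v_i+v_j)}{1+\rho}.
$$
Then $H_i\cap H_j=y+L$ and $y=tv_i-h\tau_i=tv_j-h\tau_j$. The unit vector $\tau_i$ is orthogonal to $v_i$ and to $L$, and $\inner{\tau_i}{v_j}=-\beta$. The same holds with $i$ and $j$ exchanged. In particular, for $\xi\in L$ and $s\in\IR$,
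\begin{equation}\label{norm}
|y+s\tau_i+\xi|^2=|y+s\tau_j+\xi|^2=t^2+(s-h)^2+|\xi|^2.
\end{equation}
For $a,b\geq0$, let $K(a,b)$ be the set of all $\xi\in L$ that satisfy
\begin{align}
\inner{y+a\tau_i+b\tau_j+\xi}{v_l}&\leq t\quad\mbox{for all $l\neq i,j$},\label{lin}\\
t^2+(a+b-h)^2+|\xi|^2&\leq1,\label{quad}
\end{align}
and let $f(a,b)=\vol_{n-2}K(a,b)$. By \eqref{norm}, the sets $K(s,0)$ and $K(0,s)$ are the sections of $F_i\cap B$ and $F_j\cap B$ parallel to $L$. Away from the two axes, \eqref{quad} is not the condition of lying in $B$. It is chosen so that it depends on $(a,b)$ only through $a+b$.

Conditions \eqref{lin} and \eqref{quad} define a compact convex set of triples $(a,b,\xi)$. So $f$ is bounded, has bounded support, and is log-concave by the Brunn-Minkowski inequality. Moreover $f(0,0)=\beta M_{ij}>0$, and $f$ is continuous at the origin by \eqref{three}.

\smallskip

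\noindent{\bf Part I}: The inequality.

Put $q=\tau_j-\tau_i$, so that $\inner{q}{v_j}=\beta$ and $\inner{q}{v_i}=-\beta$. In the integral $J_1(\varepsilon)=\int_0^\infty f(a,\varepsilon)\,da$, substitute $x=y+(a+\varepsilon)\tau_i+\xi\in H_i$. Condition \eqref{quad} becomes $x\in B$, condition \eqref{lin} becomes $\inner{x+\varepsilon q}{v_l}\leq t$, and $a\geq0$ becomes $\inner{x+\varepsilon q}{v_j}\leq t$. Therefore
$$
J_1(\varepsilon)=\vol_{n-1}\big\{x\in H_i\cap B:\inner{x}{v_l}\leq t-\varepsilon\inner{q}{v_l}\mbox{ for all }l\neq i\big\}.
$$
The ball does not move. Inside $H_i$, the wall $H_i\cap H_l$ moves inward with velocity $\inner{q}{v_l}/\beta_{il}$, and these walls are distinct by \eqref{three}. If $v_l=-v_i$, the corresponding constraint is void for small $\varepsilon$. Using \eqref{equil}, we find
$$
J_1'(0)=-\sum_{l\neq i}M_{il}\inner{q}{v_l}=M_{ii}\inner{q}{v_i}=-\beta M_{ii}.
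$$
By symmetry, $J_2'(0)=-\beta M_{jj}$. Now \eqref{rcs} is exactly \eqref{minor1}.

\smallskip

\noindent{\bf Part II}: The equality case.

Assume equality and let $\lambda$ be given by Lemma \ref{lem3}. Take $x\in D_i$ and write $x=y+s\tau_i+\xi$ with $\xi\in L$. Then $s>0$, since $\inner{x}{v_j}<t$. The set $D_i$ is open in the sphere $S^{n-1}\cap H_i$, which has positive dimension and contains only two points with $\xi=0$. Since $P$ is closed, we may assume that $\xi\neq0$.

At $(a,b)=(s,0)$, the point $\xi$ satisfies \eqref{lin} strictly and \eqref{quad} with equality. So $\xi$ is a boundary point of $K(s,0)$ in $L$. Shrinking $\xi$ slightly makes all the inequalities strict. Hence $f(\cdot,0)$ is positive near $s$, and $s<p_1$.

By Lemma \ref{lem3}, the convex bodies $K_\theta=K((1-\theta)s,\theta\lambda s)$, $0\leq\theta\leq1$, all have the same positive volume. By convexity, $K_\theta\supset(1-\theta)K_0+\theta K_1$. The equality case of the Brunn-Minkowski inequality \cite[Theorem 7.1.1]{Sch} says that two convex bodies of equal positive volume are translates of each other if their Minkowski average has that same volume. Thus $K_1=K_0+z$ for some $z\in L$, and comparing volumes gives $K_\theta=K_0+\theta z$.

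It follows that $\xi+\theta z$ is a boundary point of $K_\theta$. For small $\theta$ it still satisfies \eqref{lin} strictly, so it must satisfy \eqref{quad} with equality:
$$
t^2+\big(s-h+\theta(\lambda-1)s\big)^2+|\xi+\theta z|^2=1\quad\mbox{for all small $\theta\geq0$}.
$$
The coefficient of $\theta^2$ is $(\lambda-1)^2s^2+|z|^2$, so $\lambda=1$ and $z=0$. Consequently $\xi\in K(0,s)$, and $R_{ij}x=y+s\tau_j+\xi$ belongs to $F_j\subset P$.
\end{proof}

\subsection{The local minimizers}

We now combine Lemma \ref{lem2} with Proposition \ref{minor}.

\begin{proposition}\label{local}
Let $3\leq m\leq n+1$ and assume \eqref{overlap}. If $v$ is a local minimizer of $U_t$ with distinct points and $U_t(v)>0$, then $v$ is a regular simplex.
\end{proposition}

\begin{proof}
{\bf Step 1}: All the entries of $M$ are positive.

Join two distinct indices $i,j$ by an edge if $M_{ij}>0$. We claim that $i,j$ are joined whenever
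\begin{equation}\label{edge}
\rho_{ij}>2t^2-1\quad\mbox{and}\quad\min(\rho_{il},\rho_{jl})\leq\rho_{ij}\mbox{ for all }l\neq i,j.
\end{equation}
Indeed, the point $y=t(v_i+v_j)/(1+\rho_{ij})$ of $H_i\cap H_j$ then satisfies
$$
|y|^2=\frac{2t^2}{1+\rho_{ij}}<1\quad\mbox{and}\quad
\inner{y}{v_l}=t\,\frac{\rho_{il}+\rho_{jl}}{1+\rho_{ij}}<t\mbox{ for all }l\neq i,j,
$$
so $F_{ij}\cap B$ contains a neighborhood of $y$ in $H_i\cap H_j$.

Since $|\sum_iv_i|^2\geq0$, the largest $\rho_{ij}$ with $i\neq j$ is at least $-1/(m-1)$. By \eqref{overlap} and \eqref{edge}, the corresponding pair is an edge. Let $I$ be its connected component. By Lemma \ref{lem2}, there are vectors $z_1,\ldots,z_m$ with $M_{ij}=\inner{z_i}{z_j}$. If $i,j$ are joined, then $z_i,z_j\neq0$, and Proposition \ref{minor} gives $|z_i||z_j|\leq\inner{z_i}{z_j}$. So $z_j$ is a positive multiple of $z_i$. Hence $M_{ij}>0$ for all $i,j\in I$, and any row of \eqref{equil} indexed by $I$ gives a relation
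\begin{equation}\label{pos}
\sum_{j\in I}\alpha_jv_j=0\quad\mbox{with all $\alpha_j>0$}.
\end{equation}
Suppose that $I\neq\{1,\ldots,m\}$, and choose $i\in I$ and $j\notin I$ with $\rho_{ij}$ as large as possible. By \eqref{pos}, we have $\rho_{ij}\geq0>2t^2-1$. The second condition in \eqref{edge} holds by the choice of the pair. So $i,j$ are joined, a contradiction. Thus $I=\{1,\ldots,m\}$. We have also shown that equality holds in \eqref{minor1} for every pair, and therefore
\begin{equation}\label{allrefl}
R_{ij}(\overline{D_i})\subset P\quad\mbox{for all $i\neq j$}.
\end{equation}

\smallskip

\noindent{\bf Step 2}: No face $F_{il}$ is contained in $B$.

By Step 1, each $F_{il}$ has dimension $n-2$. If the $v_i$ do not span $\IR^n$, then $F_{il}$ contains a line and we are done. Otherwise \eqref{pos} shows that $m=n+1$ and that $P$ is a bounded simplex. Define $\widetilde M$ by \eqref{defM} with $F_{ij}$ in place of $F_{ij}\cap B$. The divergence theorem for constant vector fields on $F_i$ gives
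$$
\sum_{j\neq i}\widetilde M_{ij}(v_j-\rho_{ij}v_i)=0,
$$
so $\widetilde M$ also satisfies \eqref{equil}. The $v_i$ have only one linear relation up to scaling, so the symmetric matrices $M$ and $\widetilde M$ are proportional. In other words, $B$ contains the same fraction of every $F_{ij}$. If one of these faces were contained in $B$, all of them would be. Then $B$ would cont all the vertices of $P$, and $U_t(v)=0$, contrary to our assumption.

\smallskip

\noindent{\bf Step 3}: Regularity.

Let $i,j,l$ be distinct. By Steps 1 and 2, the relative interior of $F_{il}$ contains points of norm less than one and points of norm greater than one. So it contains a point $x\in S^{n-1}$. By \eqref{three}, we have $\inner{x}{v_k}<t$ for all $k\neq i,l$. Since $H_i\cap H_l$ meets the interior of $B$, it cuts the sphere $S^{n-1}\cap H_i$ transversally, and hence $x\in\overline{D_i}$. From \eqref{allrefl} and \eqref{refl},
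$$
t\geq\inner{R_{ij}x}{v_l}=t+\frac{t-\inner{x}{v_j}}{1-\rho_{ij}}\,(\rho_{jl}-\rho_{il}).
$$
The fraction is positive, so $\rho_{jl}\leq\rho_{il}$. Exchanging $i$ and $j$ gives $\rho_{jl}=\rho_{il}$. Thus all the $\rho_{ij}$ with $i\neq j$ have a common value $\rho$. Taking the inner product of \eqref{pos} with $\sum_iv_i$, we get $1+(m-1)\rho=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u=(u_1,\ldots,u_m)$ and $\mu(t)=\min_vU_t(v)$. The minimum is attained by compactness. Both $\mu(t)$ and $U_t(u)$ are continuous and nondecreasing in $t$, and we must show that they coincide.

If \eqref{overlap} fails, which is always the case for $m=2$, then the caps $C_t(u_i)$ have disjoint interiors and $\mu(t)=U_t(u)$ by the union bound.

Suppose that \eqref{overlap} holds and $\mu(t)>0$, and let $v$ be any minimizer. Its points are distinct. Otherwise we could move a repeated cap to an uncovered point and decrease $U_t$. By Proposition \ref{local}, $v$ is a regular simplex. All regular simplices with $m$ vertices are congruent under the orthogonal group, so again $\mu(t)=U_t(u)$.

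We have shown that $\mu(t)=U_t(u)$ whenever $\mu(t)>0$, and this includes all $t$ close to $1$. If $\mu$ vanishes somewhere in $(0,1)$, let $t_0<1$ be its largest zero. Letting $t\downarrow t_0$ gives $U_{t_0}(u)=0$, and so $U_t(u)=0=\mu(t)$ for all $t\leq t_0$. This proves $(i)$.

Under the assumptions of $(ii)$, condition \eqref{overlap} holds and $\mu(t)=U_t(u)>0$. We have just seen that every minimizer is then a regular simplex.
\end{proof}

\section{Theorem \ref{rot} and its applications}\label{sec3}

In this section, $n\geq2$ and $2\leq m\leq n+1$. The unit vectors $v_1,\ldots,v_m$ are arbitrary, and $u_1,\ldots,u_m$ form a regular simplex.

\subsection{Proof of Theorem \ref{rot}}
Let $Z$ first be uniform on $S^{n-1}$. For $0<t<1$, inequality \eqref{rot1} is \eqref{main1}, because the boundaries of the caps are null sets. For $t\geq1$, both sides equal one. For $t\leq0$, the right-hand side vanishes: since $\sum_iu_i=0$, the event in question forces $\inner{Z}{u_i}=0$ for all $i$.

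In general, we condition on $|Z|=r$. If $r>0$, then $Z/r$ is uniform on the sphere, and we apply the previous case with $t/r$ in place of $t$. If $r=0$, the two events coincide. Integrating in $r$ completes the proof. \qed

\subsection{The moment theorem}
Let $d$ be the geodesic distance on $S^{n-1}$. Since $\min_id(x,v_i)=\arccos\max_i\inner{x}{v_i}$, Theorem \ref{rot} says that the distance from a uniform point to the nearest center is stochastically smallest for the regular simplex. This is equivalent to the following statement, which Fejes T\'oth \cite{FT} proved for $n=3$.

\begin{proposition}
For every nondecreasing function $\varphi:[0,\pi]\to\IR$,
$$
\int_{S^{n-1}}\varphi\Big(\min_id(x,v_i)\Big)\,d\sigma(x)\geq\int_{S^{n-1}}\varphi\Big(\min_id(x,u_i)\Big)\,d\sigma(x).
$$
\end{proposition}

In other words, the regular simplex is an optimal $m$-point quantizer of the sphere for all such distortion functions at once.

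\subsection{Circumscribed simplices}
It is classical that the regular simplex has the least volume among simplices containing a given ball. We can now make this comparison on each concentric sphere separately.

\begin{proposition}
Let $S\subset\IR^n$ be a simplex containing the unit ball $B$, and let $\Delta$ be a regular simplex circumscribed about $B$. Then $\nu(S)\geq\nu(\Delta)$ for every rotation invariant Radon measure $\nu$. In particular, for all $r>0$,
$$
\vol_n(S\cap rB)\geq\vol_n(\Delta\cap rB)\quad\mbox{and}\quad\vol_n(S\setminus rB)\geq\vol_n(\Delta\setminus rB).
$$
\end{proposition}

\begin{proof}
If $v_1,\ldots,v_{n+1}$ are the outer unit normals of $S$, then $S$ contains the set $\{x:\max_i\inner{x}{v_i}\leq1\}$. Apply \eqref{rot1} with $t=1$ to the normalized restriction of $\nu$ to a large centered ball.
\end{proof}

\subsection{Unions of balls and the simplex code}
Let $B(a,R)$ denote the closed Euclidean ball with center $a$ and radius $R$.

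\begin{proposition}
Let $r,R>0$.
\begin{itemize}
\item[$(i)$] The choice $v_i=u_i$ maximizes the volume of $\bigcup_iB(rv_i,R)$ and minimizes the volume of $\bigcap_iB(rv_i,R)$.
\item[$(ii)$] For every nonincreasing function $g:[0,\infty)\to[0,\infty)$,
\begin{equation}\label{code}
\int_{\IR^n}\max_ig(|x-rv_i|)\,dx\leq\int_{\IR^n}\max_ig(|x-ru_i|)\,dx.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
For $s>0$ and $\theta\in S^{n-1}$, we have $s\theta\in B(rv_i,R)$ if and only if $\inner{\theta}{v_i}\geq t(s)$, where $t(s)=(s^2+r^2-R^2)/(2rs)$. So $s\theta$ lies outside the union when $\max_i\inner{\theta}{v_i}<t(s)$, and inside the intersection when $\max_i\inner{\theta}{-v_i}\leq-t(s)$. Applying \eqref{rot1} on each sphere and integrating in $s$ gives $(i)$. Up to null sets, the superlevel sets of the integrands in \eqref{code} are unions of congruent balls or the whole space, so $(ii)$ follows from $(i)$.
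\end{proof}

Suppose that one of $m$ equally likely signals $rv_1,\ldots,rv_m$ is sent through a channel with additive noise of density $g(|x|)$. Maximum likelihood decoding succeeds with probability equal to $1/m$ times the left-hand side of \eqref{code}. Thus the simplex code is optimal among equal-energy codes for every such noise.

\subsection{The Gaussian case}
We close by recovering the results of Mulgund \cite{Mul1,Mul2}. A Gaussian density in \eqref{code} gives the weak simplex conjecture. Every centered Gaussian vector $(X_1,\ldots,X_m)$ with unit variances has the law of $(\inner{Z}{v_i})_{i\leq m}$, where $Z$ is standard Gaussian in $\IR^m$ and the $v_i$ are unit vectors. So Theorem \ref{rot} shows that $\max_iX_i$ is stochastically largest when all the correlations equal $-1/(m-1)$. Taking expectations, we see that the regular simplex has the largest mean width among simplices inscribed in a sphere.

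\end{document}
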